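\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[A uniform Weyl bound in depth aspect]{A uniform Weyl bound for $\rm GL_2\times GL_2$ $L$-functions in depth aspect}
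\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be holomorphic or Maass newforms with trivial nebentypus, levels dividing $M$, and weights or spectral parameters at most $\mu$, where $\mu\geq1$. Let $\chi$ be a primitive non-quadratic character of conductor $\q=p^\kappa$ with $p\nmid M$. If $M\mu^{3/2}\leq \q^{25/32}$, we show that for every real $t$
$$
L\left(\tfrac12+it,f\otimes g\otimes\chi\right)\ll_\eps p^{1/3}\left(\q^4M^2(\mu+|t|)^4\right)^{1/6+\eps}.
$$
Thus the Weyl exponent holds simultaneously in the depth, level, spectral and $t$ aspects, with both forms varying.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ and $g$ be holomorphic or Maass newforms with trivial nebentypus and normalized Hecke eigenvalues $\lambda_f(n)$, $\lambda_g(n)$. Let $M$ be the least common multiple of their levels. Let $\Lambda_1,\Lambda_2$ be their Laplace eigenvalues, where a holomorphic form of weight $k$ has eigenvalue $\frac k2(1-\frac k2)$, and put $\mu=1+|\Lambda_1|^{1/2}+|\Lambda_2|^{1/2}$. Let $\chi$ be a primitive character of conductor $\q=p^\kappa$, where $p\nmid M$ is prime. Apart from the Euler factors at primes dividing $M$, the entire function $L(s,f\otimes g\otimes\chi)$ is given for $\operatorname{Re}s>1$ by
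$$
L(2s,\chi^2)\sum_{n\geq1}\frac{\lambda_f(n)\lambda_g(n)\chi(n)}{n^s}.
$$
Its analytic conductor at $s=1/2+it$ is $O(\cQ)$, where
$$
\cQ=\q^4M^2T^4,\qquad T=\mu+|t|.
$$
The conductor is $\asymp\cQ$ if the two levels are coprime or squarefree and the archimedean parameters are in general position. Convexity gives $\cQ^{1/4+\eps}$, and the Weyl bound is $\cQ^{1/6+\eps}$.

\begin{theorem}\label{main}
Suppose that $\chi^2\neq1$, which is automatic for $\kappa\geq4$. For all $f,g$ as above, all $t\in\R$ and all $\eps>0$,
\begin{equation}\label{weyl}
L\left(\tfrac12+it,f\otimes g\otimes\chi\right)\ll_\eps p^{1/3}\cQ^{1/6+\eps}\left(1+\frac{M\mu^{3/2}}{\q^{25/32}}\right)^{1/2}
\end{equation}
and
\begin{equation}\label{all}
L\left(\tfrac12+it,f\otimes g\otimes\chi\right)\ll_\eps p^{1/3}\q^{-1/3}\cQ^{1/4+\eps}.
\end{equation}
The implied constants depend on $\eps$ alone.
\end{theorem}

For fixed $f,g$ of level one, Sun \cite{Sun} obtained the bound $p^{3/4}\q^{15/16+\eps}$ at the central point, and Zhu \cite{Zhu} lowered the exponent to $9/10$. Shao and Zhang \cite{SZ} proved the hybrid estimate
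$$
L\left(\tfrac12+it,f\otimes g\otimes\chi\right)\ll_{f,g,\eps}p^{3/4}\q^{15/16+\eps}(1+|t|)^{9/10+\eps}.
$$
For varying forms, Humphries and Yang \cite{HY} made the theorem of Michel and Venkatesh \cite{MV} explicit as $L(1/2,\pi\times\pi')\ll C(\pi')^{5/2+\eps}C(\pi)^{1/2-1/64+\eps}$. The Weyl exponent was reached for a fixed $\rm GL_2$ form in the depth aspect by Blomer and Mili\'cevi\'c \cite{BM}, and for a fixed pair $f,g$ in the $t$-aspect by Blomer, Jana and Nelson \cite{BJN}. See \cite{ABK,MZ} for related bounds for triple products.

The point of Theorem \ref{main} is its uniformity. For fixed $p$, \eqref{weyl} is the Weyl bound in all parameters at once whenever $M\mu^{3/2}\leq\q^{25/32}$. There is no condition on $t$ or on the factorization of the levels, which may for instance be two large primes. Outside this range, \eqref{all} still saves $(\q/p)^{1/3}$ over $\cQ^{1/4}$.

We do not use the circle method. We start from the identity $\|\varphi_1\overline{\varphi_2}\|^2=\langle|\varphi_1|^2,|\varphi_2|^2\rangle$, as do Bernstein and Reznikov \cite{BR} and Michel and Venkatesh \cite{MV}. Our archimedean vectors are microlocalized in the sense of Nelson and Venkatesh \cite{NV}, and one step adapts the $L^4$ argument of Fefferman \cite{Fe} and C\'ordoba \cite{Co}. The idea of playing two aspects against each other is familiar from hybrid bounds such as \cite{HM}.

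\begin{remark}
One would like the bound $\cQ^{1/6+\eps}$ with no further factor, and we do not prove this. For bounded $\q$ it would be a Weyl bound in the prime level aspect. We also obtain no exponent below $1/6$. The number $25/32$ is $1-2\theta$, where $\theta=7/64$ is the exponent of Kim and Sarnak \cite{KS}. Under the Ramanujan conjecture it becomes $1$.
\end{remark}

\section{Sketch of the proof}

Suppose first that $T$ is bounded. Translate $f$ and $g$ to two vertices at distance $2\kappa$ in the tree of $\mathrm{PGL}_2(\Q_p)$. Replace each translate by a normalized sum of $R$ unipotent shifts of it, twisted by an additive character adapted to $\chi$. Multiply the two functions, and average so that the result $\Phi$ is unramified at $M$. Unfolding against an Eisenstein series and Bessel's inequality give roughly
$$
|L(\tfrac12,f\otimes g\otimes\chi)|^2\ll\frac{\q^2M}{R}\|\Phi\|^2 .
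$$

Now open $\|\Phi\|^2$ and pair $f$ with $f$ and $g$ with $g$. The constant function contributes $1/M$. The rest of the spectrum unramified at $p$ contributes $\q^{2\theta-1}$. The ramified part contributes $R^{3/2}/\q$, by an orthogonality relation valid in every unitary representation of $\mathrm{PGL}_2(\Q_p)$. The last two estimates lose nothing in $M$, because they involve only the masses $|f|^2$ and $|g|^2$ pushed down to level one. The choice $R=(\q/M)^{2/3}$ gives $|L|^2\ll\q^{4/3}M^{2/3}$ for $M\leq\q^{1-2\theta}$.

For large $T$ we also need vectors at infinity. If $|t|\ll\mu^{6/5}$, we average $T^{1/2}$ products of wave packets. Otherwise we take a single product of two chirps, whose $L^4$ norms do not grow with $t$.

\section{Proof of Theorem \ref{main}}

Write $L(s)=L(s,f\otimes g\otimes\chi)$ and $I_a(\sigma)=\int_\R|L(\frac12+\sigma+it+iu)|^2e^{-au^2}du$. Convexity of mean values gives $I_1(\sigma)\ll1+I_1(0)$ for $0\leq\sigma\leq1$. The functional equation gives $I_2(-\sigma)\ll I_1(\sigma)$ for $0\leq\sigma\leq1/\log\cQ$. Averaging $|L|^2$ over a disc of radius $1/\log\cQ$, we obtain (compare \cite{HB})
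\begin{equation}\label{point}
|L(\tfrac12+it)|^2\ll\log\cQ\left(1+\int_\R|L(\tfrac12+it+iu)|^2e^{-u^2}du\right).
\end{equation}
So it suffices to bound mean squares over intervals of length two.

Call a power $R$ of $p$ \emph{admissible} if $R=1$, or if $R>2$ and $\q^2/R^3\in12\Z_p$. We consider two sets of parameters, in which $C$ is a large absolute constant:
\begin{itemize}
\item[(I)] $D=J=B=T^{1/2}$;
\item[(II)] $D=T^{1/3}$, $J=1$, $B=\mu$, allowed only if $|t|\geq C\mu^{6/5}$.
\end{itemize}

\begin{proposition}\label{prop}
In both cases, and for every admissible $R$,
$$
\int_{t-1}^{t+1}|L(\tfrac12+i\tau)|^2d\tau\ll\cQ^\eps\,\frac{\q^2MTD}{R}\left(\frac1{MJ}+\frac{R^{3/2}}{\q}\left(1+BR^{2\theta-1}\right)+B\q^{2\theta-1}\right).
$$
\end{proposition}

To deduce \eqref{weyl}, use (II) when it is allowed and (I) otherwise. Then $TD=T^{4/3}J^{1/3}$ and $B^{3/2}J\ll\mu^{3/2}$. Put $R_0=(\q/MJ)^{2/3}$ and $\Delta=M\mu^{3/2}\q^{2\theta-1}$. The bound of the proposition is
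$$
\ll\cQ^{1/3+\eps}\,\frac{R_0}{R}\left(1+\Big(\frac R{R_0}\Big)^{3/2}\left(1+BR^{2\theta-1}\right)+\Delta\right).
$$
If $R_0<1$, take $R=1$. The middle term is then $\ll BMJ/\q\ll\Delta$.

If $R_0\geq1$, the power $R$ of $p$ in $[p^{-2/3}R_0,p^{1/3}R_0)$ satisfies $R^3\mid\q^2$. It is admissible, after division by a bounded factor when $p\leq3$. Moreover $BR_0^{2\theta-1}\leq(B^{3/2}MJ\q^{2\theta-1})^{2/3}\ll\Delta^{2/3}$.

In either case the integral is $\ll p^{2/3}\cQ^{1/3+\eps}(1+\Delta)$, and \eqref{point} gives \eqref{weyl}. For \eqref{all}, use (I) with an admissible $R$ such that $(\q/p)^{2/3}\ll R\leq\q^{2/3}$. The bracket in the proposition is then $O(T^{1/2})$. It remains to prove Proposition \ref{prop}, and by complex conjugation we may assume $t\geq0$.

\subsection{Test vectors}

Let $G=\mathrm{PGL}_2$ and $X=G(\Q)\backslash G(\mathbb A)$. The group $G(\mathbb A)$ acts on functions by right translation. Let $K_v$ be the standard maximal compact subgroups, let $K_M=\prod_{\ell\mid M}K_\ell$, and let $K_0(\ell^m)\subset K_\ell$ be the usual congruence subgroup. We give $X$, $K_v$, $\Z_\ell$ and $\Z_\ell^\times$ measure one, and write $\E$ for an average. Put
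$$
n(u)=\mat1u01,\qquad n'(u)=\mat10u1,\qquad a(y)=\mat y001 .
$$

Let $\pi_1,\pi_2$ be the representations generated by $f,g$. Their local Whittaker models carry the invariant norms $\|W\|^2=\int|W(a(y))|^2d^\times y$. For $\nu=1,2$ let $W_{\nu,\ell}$ be the newvector at $\ell$, so that for example $W_{1,\ell}(a(\ell^j))=\lambda_f(\ell^j)\ell^{-j/2}$. For a smooth $W\in\pi_{\nu,\infty}$, let $\varphi_W\in\pi_\nu$ have Whittaker function $W\otimes\bigotimes_\ell W_{\nu,\ell}$. For $d\mid M$ put $\varphi^d_W=a_M(M/d)\varphi_W$, where the subscript means that the matrix is placed at the primes dividing $M$.

Let $\chi_\tau$ be the idele class character with $\chi_\tau(\ell)=\chi(\ell)\ell^{-i\tau}$ at $\ell\neq p$. For local Whittaker functions $W_1,W_2$ put
$$
\cZ_v(\gamma;W_1,W_2)=\int_{\Q_v^\times}W_1\overline{W_2}(a(y)\gamma)\,\chi_\tau(y)|y|^{-1/2}d^\times y .
$$
This converges absolutely, since $\theta<1/4$. As a function of $\gamma$ it lies in a unitary principal series. Hence, for every $\gamma$,
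\begin{equation}\label{norm}
\|\cZ_v\|^2:=\int_{K_v}|\cZ_v(k)|^2dk\asymp\int_{\Q_v}|\cZ_v(n'(s)\gamma)|^2ds .
\end{equation}

\begin{lemma}\label{arch}
We have $\|\varphi_W\|\ll\cQ^\eps\|W\|$. In both cases there are an integer $J_0\asymp J$ and smooth unit vectors $W_\nu^j\in\pi_{\nu,\infty}$, $1\leq j\leq J_0$, with the following properties.
\begin{itemize}
\item[(a)] $\cZ_\infty=\E_j\,\cZ_\infty(\,\cdot\,;W_1^j,W_2^j)$ satisfies $\|\cZ_\infty\|^2\gg(TD)^{-1}$ for $|\tau-t|\leq1$.
\item[(b)] $\|\E_j\,W_1^j\otimes\overline{W_2^j}\|^2\ll1/J$.
\item[(c)] For each $d\mid M$, the function $\rho_\nu=\E_j\int_{K_M}|k\varphi^d_{W_\nu^j}|^2dk$ satisfies $\|\rho_\nu\|^2\ll\cQ^\eps B$.
\end{itemize}
\end{lemma}

At $p$ we use the following element of $G(\Q_p)$ and operators on $K_p$-fixed vectors:
$$
w=\mat01{\q^2}0,\qquad S_\alpha=R^{-1/2}\sum_{j\bmod R}e\Big(\frac{\alpha j}R\Big)\,n\Big(\frac jR\Big).
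$$

\begin{lemma}\label{padic}
There are $\alpha,\beta$ prime to $p$ such that $\cZ_p=\cZ_p(\,\cdot\,;S_\alpha W_{1,p},wS_\beta W_{2,p})$ satisfies $\|\cZ_p\|^2\gg R/\q^2$ for all $\tau$.
\end{lemma}

These lemmas are proved in Sections \ref{s4} and \ref{s6}. With their data we define
$$
\Phi=\E_j\;S_\alpha\varphi_{W_1^j}\cdot\overline{wS_\beta\varphi_{W_2^j}},\qquad
\Phi^d=\int_{K_M}k\,a_M(M/d)\Phi\,dk .
$$

\subsection{Rankin--Selberg unfolding}

Let $h=\otimes h_v$ satisfy $h(n(u)a(y)\gamma)=\chi_\tau(y)|y|^{1/2}h(\gamma)$, and let $\Eis(h)$ be its Eisenstein series. Write $h_\ell^\circ$ for the section equal to $1$ on $K_\ell$, and take $h_\ell=h^\circ_\ell$ for $\ell\nmid pM$. Unfolding \cite{Ja} gives
\begin{equation}\label{RS}
\int_X\Phi\,\Eis(h)=c_0\,\frac{L^{(M)}(\frac12+i\tau)}{L^{(M)}(1+2i\tau,\chi^2)}\prod_{v\mid pM\infty}\int_{K_v}\cZ_v(k)h_v(k)\,dk .
\end{equation}
Here $c_0>0$ is absolute, the superscript removes the Euler factors at $M$, and $\cZ_\ell$ is formed with the newvectors for $\ell\mid M$. For $v=p,\infty$ we choose $h_v=\overline{\cZ_v}/\|\cZ_v\|$.

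Let $\ell^m\,\|\,M$ with $m\geq1$, and put $\zeta=\chi_\tau(\ell)\ell^{-1/2}$. For $k\in K_\ell$ with lower left entry $c$ and $j\geq0$, we have $h_\ell^\circ(ka(\ell^{-j}))=\zeta^{j-2\min(v_\ell(c),j)}$. Therefore
$$
h_\ell:=a(\ell^{-m})h_\ell^\circ-\zeta\,a(\ell^{1-m})h_\ell^\circ
$$
restricts on $K_\ell$ to $\zeta^{-m}(1-\zeta^2)$ times the indicator function of $K_0(\ell^m)$. The local integral in \eqref{RS} is then
$$
\zeta^{-m}(1-\zeta^2)\operatorname{vol}(K_0(\ell^m))\sum_{j\geq0}\lambda_f(\ell^j)\lambda_g(\ell^j)\zeta^j .
$$
One of the forms, say $f$, is ramified at $\ell$, so $\lambda_f(\ell^j)=\lambda_f(\ell)^j$ and $|\lambda_f(\ell)|\leq\ell^{-1/2}$. The series is thus an Euler factor of $g$ at an argument of modulus at most $1/\ell$. It follows that the local integral has modulus $\gg\ell^{-m/2}$.

The removed Euler factors are $O(1)$ each, and $L(1+2i\tau,\chi^2)\ll\cQ^\eps$ because $\chi^2\neq1$. Expand the product of the $h_\ell$ over $\ell\mid M$, and move the translations onto $\Phi$. By Lemmas \ref{arch}(a) and \ref{padic}, for $|\tau-t|\leq1$,
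$$
|L(\tfrac12+i\tau)|^2\ll\cQ^\eps\,\frac{\q^2MTD}R\sum_{d\mid M}\frac1d\left|\int_X\Phi^d\,\Eis(h^*_\tau)\right|^2 .
$$
Here $h^*_\tau$ has components $h_p$, $h_\infty$, and $h_\ell^\circ$ elsewhere, so it has norm one. Bessel's inequality for the continuous spectrum \cite{GJ} states that $\int_\R\sup_{\|h\|=1}|\int_X\Psi\Eis(h)|^2d\tau\ll\|\Psi\|^2$ for rapidly decreasing $\Psi$. Hence
\begin{equation}\label{bessel}
\int_{t-1}^{t+1}|L(\tfrac12+i\tau)|^2d\tau\ll\cQ^\eps\,\frac{\q^2MTD}R\sum_{d\mid M}\frac{\|\Phi^d\|^2}d .
\end{equation}

\subsection{Opening the square}

For a power $r$ of $p$, let $\cT_r=\int_{K_p}k\,a(r)\,dk$ act on $K_p$-invariant functions. By \cite{KS}, on the orthogonal complement of the functions $\omega\circ\det$ with $\omega^2=1$ we have
\begin{equation}\label{gap}
\|\cT_r\|\ll r^{\theta-1/2+\eps}.
\end{equation}
The next lemma is proved in Section \ref{s5}.

\begin{lemma}\label{key}
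Let $\phi_{1,b},\phi_{2,b}$ be bounded $K_p$-invariant functions on $X$, indexed by a finite set. Put $\rho_\nu=\E_b|\phi_{\nu,b}|^2$ and
$$
\Phi_{\alpha,\beta}=\E_b\,S_\alpha\phi_{1,b}\cdot\overline{wS_\beta\phi_{2,b}},\qquad \Phi_*=\E_b\,\phi_{1,b}\cdot\overline{w\phi_{2,b}} .
$$
For admissible $R$ and $\alpha,\beta$ prime to $p$,
$$
\|\Phi_{\alpha,\beta}\|^2\ll\|\Phi_*\|^2+\frac1\q\sum_{r\mid R}r^{3/2}\|\cT_r\rho_1\|\,\|\cT_r\rho_2\| .
$$
\end{lemma}

We apply this with $b=(j,k)$ and $\phi_{\nu,b}=k\varphi^d_{W_\nu^j}$, where $k$ runs over a finite quotient of $K_M$. Then $\Phi_{\alpha,\beta}=\Phi^d$, and $\rho_\nu$ is the function in Lemma \ref{arch}(c). It is invariant under every $K_\ell$, so it is orthogonal to $\omega\circ\det$ for $\omega\neq1$. Its mean is $O(\cQ^\eps)$. By \eqref{gap},
\begin{equation}\label{rho}
\|\cT_r\rho_\nu\|^2\ll\cQ^\eps(1+Br^{2\theta-1}).
\end{equation}

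Since $w\in K_pa(\q^2)K_p$, we have
$$
\|\Phi_*\|^2=\E_{b,b'}\big\langle\phi_{1,b}\overline{\phi_{1,b'}},\,\cT_{\q^2}(\phi_{2,b}\overline{\phi_{2,b'}})\big\rangle .
$$
Note that $\E_{b,b'}\|\phi_{\nu,b}\overline{\phi_{\nu,b'}}\|^2=\|\rho_\nu\|^2$. So by \eqref{gap} and Cauchy--Schwarz, the part orthogonal to the characters contributes $\ll\cQ^\eps B\q^{2\theta-1}$. Only the $O(M^\eps)$ characters $\omega$ unramified outside $M$ occur. With $\Xi(x,x')=\E_b\,\phi_{1,b}(x)\overline{\phi_{2,b}(x')}$, each of them contributes
$$
\iint\omega(\det x)\omega(\det x')\,|\Xi(x,x')|^2dx\,dx'\leq\|\Xi\|^2 .
$$

The vector $\Xi\in\pi_1\otimes\overline{\pi_2}$ factors over the places. Before the average over $K_M$, its squared norm is $\ll\cQ^\eps/J$ by Lemma \ref{arch}. Let $\ell\mid M$ and $m'=v_\ell(M/d)$. Averaging over $K_\ell$ reduces the norm at least as much as averaging over $n(\Z_\ell)$. Conjugated by $a(M/d)$, the latter average restricts $W_{1,\ell}(a(y))\overline{W_{2,\ell}(a(y'))}$ to the set $y-y'\in\ell^{m'}\Z_\ell$. If, say, $f$ is ramified at $\ell$, then $|W_{1,\ell}(a(y))|^2d^\times y\leq2\,dy$ and $\|W_{1,\ell}\|\geq1$. So the squared norm is multiplied by at most $2\ell^{-m'}$. Altogether
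\begin{equation}\label{star}
\|\Phi_*\|^2\ll\cQ^\eps\Big(\frac d{MJ}+B\q^{2\theta-1}\Big).
\end{equation}

\subsection{Conclusion}

Lemma \ref{key}, \eqref{rho} and \eqref{star} give
$$
\|\Phi^d\|^2\ll\cQ^\eps\left(\frac d{MJ}+\frac{R^{3/2}}\q\left(1+BR^{2\theta-1}\right)+B\q^{2\theta-1}\right).
$$
Inserting this in \eqref{bessel} proves Proposition \ref{prop}.

\section{Proof of Lemma \ref{arch}}\label{s4}

We regard $W(a(y))$ as a function of $z=2\pi y$. Every element of $C_c^\infty(\R^\times)$ is a smooth vector. The generators of $n(u)$, $a(e^u)$ and $n'(u)$ act by
\begin{equation}\label{lie}
\sE=iz,\qquad\sH=z\partial_z,\qquad\sF=i(z\partial_z^2+\Lambda/z),
\end{equation}
where $\Lambda=\Lambda_\nu$. They satisfy $[\sH,\sE]=\sE$, $[\sH,\sF]=-\sF$ and $[\sE,\sF]=2\sH$. Below, $\sY$ and $\sY_k$ denote any of these three operators.

\subsection{Fourth moments}

Fix $\nu$ and $d$, and put
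$$
\rho(W,W')=\int_{K_M}k\varphi^d_W\cdot\overline{k\varphi^d_{W'}}\,dk,\qquad N(W)=\|\rho(W,W)\|^{1/2}.
$$
Then $N$ is a $G(\R)$-invariant norm, and $\|\rho(W,W')\|\leq N(W)N(W')$. The functions $\rho(W,W')$ live on $\mathrm{SL}_2(\Z)\backslash\mathrm{SL}_2(\R)$.

Let $\cB(Y)$ denote the functions $Y^{1/2}V(Y(z-1))$ supported in $[1/2,2]$, with $V$ in a bounded subset of $C_c^\infty(\R)$. This subset may change from line to line, and implied constants may depend on it.

\begin{lemma}\label{four}
{\rm(1)} $\|\varphi_W\|\ll\cQ^\eps\|W\|$.

{\rm(2)} Let $1\leq S\ll\cQ^2$. Suppose that $W=\sum_{j\leq J_0}c_jW^j$ satisfies $\|W\|\ll1$ and $\|\sY W\|\ll S$ whenever $\sum|c_j|^2=1$. Then $\|\E_j\,\rho(W^j,W^j)\|^2\ll\cQ^\eps S/J_0$.

{\rm(3)} If $W\in\cB(Y)$ and $1\leq Y\leq\cQ$, then $N(W)^4\ll\cQ^\eps\mu$.
\end{lemma}

\begin{proof}
(1) Let $\mathcal E$ be the spherical Eisenstein series of level one at $1+\eps$. It satisfies $\mathcal E(x)\gg\operatorname{ht}(x)\gg1$, where $\operatorname{ht}$ is the height in the cusp. We claim that if $\|W\|\ll1$ and $\|\sY W\|\ll\cQ^2$, then
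\begin{equation}\label{cusp}
\int_X|\varphi_W^d|^2\,\mathcal E\ll\cQ^\eps .
\end{equation}
Indeed, the integral unfolds to a constant times $\prod_v\int_{K_v}\int|W_v(a(y)k)|^2|y|^\eps d^\times y\,dk$, where the $W_v$ are the components of $\varphi_W^d$. The primes $\ell\nmid M$ give at most $\sum|\lambda(n)|^2n^{-1-\eps}$, which is $\ll(M\mu)^\eps$ by \cite{Li,Mol}. If $\ell^m\,\|\,M$, then $kW_\ell$ is fixed by the principal congruence subgroup of level $\ell^m$. So $|y|\leq\ell^m$ on its support, and the factor is $\ll\ell^{m\eps}$. At infinity we use H\"older's inequality and $\|\sE kW\|\ll\cQ^2$. This proves \eqref{cusp}. Part (1) follows, because $W\mapsto\varphi_W$ is a multiple of an isometry.

(2) Let $e_n$ be an orthonormal basis of weight vectors, with $e_n$ of weight $n$, and put
$$
\mathfrak m=\sum_n(1+n^2/S^2)^{-1}\rho(e_n,e_n).
$$
By (1), $\int\mathfrak m\ll\cQ^\eps S$. Let $\Omega$ be a fixed compact neighbourhood of $1$ in $\mathrm{SL}_2(\R)$. For $\gamma\in\Omega$, the expansion $\gamma^{-1}W=\sum a_ne_n$ has $\sum|a_n|^2(1+n^2/S^2)\ll1$. Apply Cauchy--Schwarz to $\varphi^d_W(xk)=\sum a_n\varphi^d_{e_n}(x\gamma k)$, take the supremum over $(c_j)$, and integrate over $k\in K_M$. This gives
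$$
\sum_j\rho(W^j,W^j)(x)\ll\mathfrak m(x\gamma).
$$
The map $\gamma\mapsto x\gamma$ has multiplicity $\ll\operatorname{ht}(x)$ on $\Omega$. Integrating over $\Omega$ therefore bounds the left side by $\cQ^\eps S\,\mathcal E(x)$. Now (2) follows from \eqref{cusp}.

(3) Put $S=Y+\mu$. By \eqref{lie}, part (2) applies to the single vector $W(z/S)$, so
\begin{equation}\label{base}
N(W)^4\ll\cQ^\eps(Y+\mu).
\end{equation}
We may therefore assume that $Y>\mu\cQ^\eps$ and that $\cQ$ is large. Put $Z=Y^{1/2}$ and $Q_1=\cQ^{\eps_1}$, with $\eps_1>0$ arbitrarily small. We show that
\begin{equation}\label{step}
N(W)\ll Q_1^{O(1)}N_0,\qquad N_0=\sup_{W'\in\cB(Z)}N(W').
\end{equation}
Applying this $O(\log(1/\eps))$ times and then using \eqref{base} proves (3).

Fix $U\in C_c^\infty(-\pi,\pi)$ equal to $1$ on $[-1,1]$, and let $U_j=n(jZ)\,Z^{1/2}U(Z(z-1))$. The Fourier series of $W$ on $|z-1|\leq\pi/Z$ gives
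$$
W=\sum_jc_jU_j,\qquad c_j\ll_AZ^{-1/2}(1+|j|/Z)^{-A}.
$$
Since $N(U_j)\leq N_0$, we may discard the terms with $|j|>ZQ_1$.

As $\mu\leq Z^2$, the operators $Z(\sE-i)$, $Z^{-1}\sH$ and $Z^{-3}(\sF-i\Lambda)$ preserve $\cB(Z)$. Also
\begin{align*}
n(-u)(\sH-iu)n(u)&=\sH+u(\sE-i),\\
n(-u)(\sF-i\Lambda+iu^2)n(u)&=\sF-i\Lambda-2u\sH-u^2(\sE-i).
\end{align*}
By the Leibniz rule, $\rho_{j,j'}=\rho(U_j,U_{j'})$ satisfies, for each fixed $m\geq0$,
\begin{align*}
\|(\sH-iZ(j-j'))^m\rho_{j,j'}\|&\ll(ZQ_1)^mN_0^2,\\
\|(\sF+iZ^2(j^2-j'^2))^m\rho_{j,j'}\|&\ll(Z^3Q_1^2)^mN_0^2 .
\end{align*}
The operators $\sH$ and $\sF$ are skew-adjoint. Hence $\langle\rho_{j_1,j_2},\rho_{j_3,j_4}\rangle\ll\cQ^{-10}N_0^4$ unless
$$
|j_1-j_2-j_3+j_4|\leq Q_1^2,\qquad|j_1^2-j_2^2-j_3^2+j_4^2|\leq ZQ_1^3 .
$$
Given $j_1,j_2$, these inequalities have $\ll Q_1^{O(1)}Z/(1+|j_1-j_2|)$ solutions. So there are $\ll Q_1^{O(1)}Z^2$ such quadruples in all. Each contributes $O(Z^{-2}N_0^4)$ to $N(W)^4$, which proves \eqref{step}.
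\end{proof}

\subsection{The local integral}

Let $T$ be large, $T^{1/3}\leq D\leq T^{1/2}$ and $z_0\in[0.9T,1.1T]$. Suppose that unit vectors $W_\nu\in\pi_{\nu,\infty}$ and real numbers $\xi_\nu(\sY)\ll T$ with $\xi_\nu(\sE)=z_0$ satisfy
\begin{gather}
\big\||y|^{it}W_1-W_2\big\|\leq\tfrac1{10},\qquad\|(\sF-i\xi_\nu(\sF))W_\nu\|\ll D,\label{c1}\\
\Big\|\prod_{k=1}^m(\sY_k-i\xi_\nu(\sY_k))W_\nu\Big\|\ll_mT^{2m/3}\qquad(m\geq1).\label{c2}
\end{gather}
We claim that for a small constant $c>0$, $|s|\leq c/D$ and $|\tau-t|\leq1$,
\begin{equation}\label{local}
\cZ_\infty(n'(s);W_1,W_2)=\Big(\frac{z_0}{2\pi}\Big)^{i(\tau-t)-1/2}e^{is(\xi_1(\sF)-\xi_2(\sF))}(1+\delta),\qquad|\delta|\leq\tfrac15 .
\end{equation}

Put $U=n'(s)W_\nu$. Since $n'(-s)\sE n'(s)=\sE+2s\sH-s^2\sF$, \eqref{c2} gives $\|(z-z_0)^mU\|\ll_mT^{2m/3}$. So $U$ has mass $O_A(T^{-A})$ outside $|z-z_0|\leq T^{3/4}$.

We also need a bound near $z=0$. By Sobolev's inequality in $\log|z|$, the functions $U$, $\sH U$ and $\sF U$ are $O(T^2)$ and tend to $0$ there. Write $\Lambda=s_1s_2$ with $s_1+s_2=1$. Then
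$$
(\sH-s_1)(\sH-s_2)U=-iz\,\sF U .
$$
Each $s_k$ has real part either $\geq25/64$ or $\leq0$. Solve the two first order equations in turn, integrating from $\pm1$ in the first case and from $0$ in the second. This gives $U\ll T^3|z|^{1/3}$ for $|z|\leq1$.

Thus the range $|z|\leq T^{-48}$ contributes $O(T^{-2})$ to \eqref{local}, and so does the rest of the range $|z-z_0|>T^{3/4}$. In the remaining range, $|y|^{i(\tau-t)-1/2}$ is constant up to a factor $1+O(T^{-1/4})$. Finally $\|U-e^{is\xi_\nu(\sF)}W_\nu\|\ll c$ by \eqref{c1}. Together with the first part of \eqref{c1}, this proves \eqref{local}.

\subsection{Case (I)}

We may add a large constant to $T$. Choose a line through $(T,0)$ in the $(z,\sigma)$-plane on which
$$
(\Lambda_1-\Lambda_2-t^2)(z-T)=2tT\sigma .
$$
Take $J_0=\lfloor T^{1/2}/10\rfloor$ points $(z_j,\sigma_j)$ on it, starting at $(T,0)$ and spaced $T^{1/2}$ apart. Fix a nonzero $V\in C_c^\infty(\R)$, and define unit vectors
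$$
W_2^j=c_jT^{1/4}V\Big(\frac{z-z_j}{T^{1/2}}\Big)z^{i\sigma_j},\qquad W_1^j=|y|^{-it}W_2^j,\qquad c_j\asymp1 .
$$
Let $\xi_2$ take the values $z_j$, $\sigma_j$, $(\Lambda_2-\sigma_j^2)/z_j$ on $\sE,\sH,\sF$. Define $\xi_1$ in the same way with $\sigma_j-t$ and $\Lambda_1$.

By \eqref{lie}, each operator $T^{-1/2}(\sY-i\xi_\nu(\sY))$ preserves the shape of $W_\nu^j$, with $V$ staying in a bounded set. So \eqref{c1} and \eqref{c2} hold. By the choice of line,
$$
\xi_1(\sF)-\xi_2(\sF)=(\Lambda_1-\Lambda_2-t^2)/T
$$
is independent of $j$. For fixed $s$, the $J_0$ numbers \eqref{local} therefore lie in a sector of angle less than $1$, and their average has modulus $\gg T^{-1/2}$. Now \eqref{norm} gives (a).

Two functions of the above shape with indices $j,j'$ and the same $\nu$ have inner product $\ll(1+|j-j'|)^{-2}$, by disjointness of supports or by partial integration. This gives (b). It also gives the hypothesis of Lemma \ref{four}(2) with $S=T$, and hence (c).

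\subsection{Case (II)}

We may replace $T$ by $t$, so that $T$ is large and $\mu\leq T^{5/6}$. Put $Y=T^{2/3}=D^2$, and define unit vectors
$$
W_1^*=c_1D^{1/2}V\big(D(z/T-1)\big)e^{-2i\sqrt{Tz}},\qquad W_2^*=|y|^{it}W_1^* .
$$
Their phases $\varpi_\nu$ satisfy $z\varpi_1'=-\sqrt{Tz}$ and $z\varpi_2'=T-\sqrt{Tz}$. Let $\sN=\sF-2\sH-\sE$. By \eqref{lie}, up to errors of norm $O(D)$, the operators $\sH,\sF,\sN$ multiply $W_\nu^*$ by
$$
iz\varpi_\nu',\qquad i\big(\Lambda_\nu/T-z\varpi_\nu'^2\big),\qquad i\big(\Lambda_\nu/T-z(\varpi_\nu'+1)^2\big).
$$
On the support we have $z\varpi_1'^2=T$ and $z(\varpi_2'+1)^2=T+O(D)$. Put $T_\nu=\Lambda_\nu/T-T=-T+O(Y)$ and
\begin{align*}
(\sE_1,\sH_1,\sF_1)&=(\sF/T_1,\ \sF-\sH,\ -T_1\sN),\\
(\sE_2,\sH_2,\sF_2)&=(\sN/T_2,\ \sH-\sF,\ -T_2\sF).
\end{align*}
Then
\begin{equation}\label{chirp}
\|(\sE_\nu-i)W_\nu^*\|\ll1/Y,\qquad\|\sH_\nu W_\nu^*\|\ll Y .
\end{equation}
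Each triple has the commutation relations of $(\sE,\sH,\sF)$, so it is the conjugate of $(\sE,\sH,\sF)$ by some $\gamma_\nu\in G(\R)$.

Write $\gamma_\nu^{-1}W_\nu^*=Y^{1/2}V_\nu(Y(z-1))$, and let $C_1$ be a large constant. By \eqref{chirp}, this vector has mass $O(C_1^{-2})$ outside $|z-1|\leq C_1/Y$, and $V_\nu,V_\nu'$ are bounded in $L^2(-2C_1,2C_1)$. Cut $V_\nu$ off smoothly, mollify it at scale $1/C_1$, and normalize. This produces a unit vector of $\cB(Y)$ within $1/100$ of $\gamma_\nu^{-1}W_\nu^*$. Let $W_\nu$ be its translate by $\gamma_\nu$.

We take $J_0=1$ and $W_\nu^1=W_\nu$. Then (b) is trivial, and (c) follows from Lemma \ref{four}(3) and the invariance of $N$. The first part of \eqref{c1} is clear.

The operators $Y(\sE-i)$, $Y^{-1}\sH$ and $Y^{-2}(\sF-i\Lambda_\nu)$ preserve $\cB(Y)$. Conjugating by $\gamma_1$, we see that
$$
D^{-1}(\sF-iT_1),\qquad Y^{-1}(\sF-\sH),\qquad D^{-1}(\sN+i\Lambda_1/T_1)
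$$
preserve $\gamma_1\cB(Y)$. For $\gamma_2\cB(Y)$, the same holds for $D^{-1}(\sN-iT_2)$, $Y^{-1}(\sF-\sH)$ and $D^{-1}(\sF+i\Lambda_2/T_2)$. Since $\sE=2(\sF-\sH)-\sF-\sN$ and $\Lambda_\nu/T_\nu\ll Y$, we obtain \eqref{c1} and \eqref{c2} with $z_0=T$. Now (a) follows from \eqref{local} and \eqref{norm}. This proves Lemma \ref{arch}.

\section{Proof of Lemma \ref{key}}\label{s5}

We may assume $R>1$. All matrices in this section lie in $G(\Q_p)$.

(1) \emph{Expansion in characters.} For a unit $u$ we have $a(u)\Phi_{\alpha,\beta}=\Phi_{\alpha/u,\beta u}$. So for units $\alpha,\beta$,
$$
\|\Phi_{\alpha,\beta}\|^2=\sum_{\psi\bmod R}c(\psi)\psi(\alpha\beta),\qquad c(\psi)=\E_{\alpha,\beta\text{ units}}\,\overline\psi(\alpha\beta)\|\Phi_{\alpha,\beta}\|^2 .
$$
By positivity we may extend the average to all $\alpha,\beta\bmod R$. Orthogonality then gives
$$
|c(\psi)|\leq\frac4{R^2}\sum_{j,j'\bmod R}\big\|\E_b\,n(j/R)\phi_{1,b}\cdot\overline{wn(j'/R)\phi_{2,b}}\big\|^2=4\|\Phi_*\|^2 .
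$$
The last equality holds because $n(-j/R)wn(j'/R)$ is a primitive integral matrix of determinant $-\q^2$, and so lies in $K_pwK_p$. We use this bound for the at most four characters with $\psi^2=1$.

From now on $\psi^2\neq1$ and $\psi$ has conductor $r$. Then $\psi^2$ has conductor $r$ if $p$ is odd. If $p=2$, it has conductor $r/2$, and $r\geq16$. For $L$ a power of $p$, let $\Pi_L$ be the orthogonal projection given by averaging $n(u)$ over $u\in L^{-1}\Z_p$. For fixed $b,b'$ put
$$
\Theta_{\nu,\psi}=\frac1r\sum_{j,j'\bmod r}\psi(j-j')\,n(j/r)\phi_{\nu,b}\cdot\overline{n(j'/r)\phi_{\nu,b'}} .
$$
We have
$$
\|\Phi_{\alpha,\beta}\|^2=\E_{b,b'}\big\langle S_\alpha\phi_{1,b}\overline{S_\alpha\phi_{1,b'}},\ w\big(S_\beta\phi_{2,b}\overline{S_\beta\phi_{2,b'}}\big)\big\rangle .
$$
The average of $\overline\psi(\alpha)e(\alpha u)$ over units $\alpha$ vanishes unless $u=m/r$ with $p\nmid m$. In that case it equals $\psi(m)$ times a constant of modulus at most $2r^{-1/2}$. Hence
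\begin{equation}\label{cpsi}
|c(\psi)|\leq\frac4r\,\E_{b,b'}\big|\langle\Pi_R\Theta_{1,\psi},\,w\Pi_R\Theta_{2,\overline\psi}\rangle\big| .
\end{equation}

The cosets in $K_pa(r)K_p/K_p$ correspond equivariantly to the points of $\mathbb P=\mathbb P^1(\Z/r\Z)$, with $n(j)a(r)$ corresponding to $j$. Write $\phi^{[z]}$ for the translate of $\phi$ by the coset $z\in\mathbb P$. Dropping the index $\nu$, we have
$$
\vartheta_\psi:=a(r)\Theta_\psi=\frac1r\sum_{z,z'\in\mathbb P}v_\psi(z,z')\,\phi_b^{[z]}\,\overline{\phi_{b'}^{[z']}},
$$
where $v_\psi(j,j')=\psi(j-j')$ on $(\Z/r\Z)^2$ and $v_\psi=0$ elsewhere. An element $k=(k_{ij})$ of $K_0(r)$ multiplies both $v_\psi$ and $\vartheta_\psi$ by $\psi(k_{22}/k_{11})$.

(2) \emph{Decay of unipotent averages.} Suppose $2u\notin\Z_p$. Then there is $c\in r\Z_p$ such that $s=1+uc$ is a unit with $\psi^2(s)\neq1$. The identity
$$
\mat s0c1n(u)=n(u)\mat10cs
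$$
shows that $\vartheta_\psi$ and $n(u)\vartheta_\psi$ are eigenvectors of $\mat s0c1$ with the distinct eigenvalues $\overline\psi(s)$ and $\psi(s)$. So they are orthogonal. Consequently
\begin{equation}\label{decay}
\|\Pi_L\Theta_\psi\|^2=\|\Pi_{L/r}\vartheta_\psi\|^2\leq\frac{2r}L\|\vartheta_\psi\|^2\qquad(r\mid L).
\end{equation}

Next let $c\in R\Z_p$ and $u\in(r/R)\Z_p$, so that $s=1+cu\equiv1\pmod r$. Then
$$
n'(c)n(u)=n(u/s)\mat{1/s}0cs .
$$
The last matrix fixes $\vartheta_\psi$, and $u\mapsto u/s$ preserves the measure on $(r/R)\Z_p$. So $n'(R\Z_p)$ fixes $\Pi_{R/r}\vartheta_\psi$, and hence $n'(rR\Z_p)$ fixes $\Pi_R\Theta_\psi$.

Since $wn'(c)=n(c/\q^2)w$, the vector $w\Pi_R\Theta_{2,\overline\psi}$ is fixed by $\Pi_L$ with $L=\q^2/(rR)$. This $L$ is a multiple of $R$, because $R^3\mid\q^2$. By \eqref{decay},
\begin{equation}\label{pair}
\big|\langle\Pi_R\Theta_{1,\psi},w\Pi_R\Theta_{2,\overline\psi}\rangle\big|\leq\|\Pi_L\Theta_{1,\psi}\|\,\|\Pi_R\Theta_{2,\overline\psi}\|\leq\frac{2r^{3/2}}\q\|\vartheta_{1,\psi}\|\,\|\vartheta_{2,\overline\psi}\| .
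\end{equation}

(3) \emph{The sum over $\psi$.} Split the characters of conductor $r$ with $\psi^2\neq1$ into two sets, neither containing a conjugate pair. Let $\psi,\psi'$ lie in the same set, so that $\psi\psi'\neq1$. We claim that for $k\in K_p$,
\begin{equation}\label{orth}
\langle kv_\psi,v_{\psi'}\rangle=0\quad\text{unless }\psi=\psi'\text{ and }r\mid2k_{21}.
\end{equation}
The double cosets of $K_0(r)$ in $K_p$ are represented by $n'(c)$ with $c\mid r$, and the case $c=r$ is clear. Let $c<r$, and suppose that the inner product is nonzero. We use the identities
$$
\mat1u0sn'(c)=n'(c)\mat su01\quad(s=1+uc),\qquad a(s)n'(c)=n'(c)\mat s0{c(1-s)}1 .
$$
Comparing eigenvalues, the first shows that $\psi\psi'=1$ on units $\equiv1\pmod c$. So $p\mid c$, and $4\mid c$ if $p=2$. The second shows that $\psi=\psi'$ on units $\equiv1\pmod{r/c}$. Hence the conductor of $\psi^2$ divides $\max(c,r/c)$. This is impossible for odd $p$. For $p=2$ it forces $c=r/2$, and then $\psi=\psi'$. This proves \eqref{orth}.

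Thus the Gram matrix of the vectors $kv_\psi$, with $k\in K_p/K_0(r)$ and $\psi$ in one set, has at most two nonzero entries in each row. Each entry has modulus at most $r^2$. Since $[K_p:K_0(r)]=|\mathbb P|\asymp r$, Bessel's inequality gives, for every $x\in X$,
\begin{align*}
\sum_\psi\int_{K_p}|\vartheta_\psi(xk)|^2dk&\ll\frac1r\sum_{z,z'\in\mathbb P}\big|\phi_b^{[z]}(x)\,\phi_{b'}^{[z']}(x)\big|^2\\
&\ll r\,\cT_r|\phi_b|^2(x)\,\cT_r|\phi_{b'}|^2(x).
\end{align*}
Integrating over $x$ and averaging over $b,b'$, we get $\E_{b,b'}\sum_\psi\|\vartheta_{\nu,\psi}\|^2\ll r\|\cT_r\rho_\nu\|^2$. By \eqref{cpsi}, \eqref{pair} and Cauchy--Schwarz, these characters contribute
$$
\sum_\psi|c(\psi)|\ll\frac{r^{3/2}}\q\|\cT_r\rho_1\|\,\|\cT_r\rho_2\| .
$$
Summing over $r\mid R$ proves the lemma.

\section{Character sums}\label{s6}

It remains to prove Lemma \ref{padic}. Put $P=\q/R$ and $\gamma_s=n'(s)\mat01\q0$. By \eqref{norm}, it suffices to show that
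\begin{equation}\label{goal}
\int_{\Z_p^\times}|\cZ_p(\gamma_s)|^2ds\gg R/\q^2 .
\end{equation}
With $u=Pj$ and $v=Pj'$, we have in $G(\Q_p)$
$$
\gamma_s\,n(j/R)=\mat01\q{s+u},\qquad\gamma_s\,w\,n(j'/R)=\mat\q v{s\q}{1+sv}.
$$
For a unit $s$, these matrices lie in $n(x_1)a(\q)K_p$ and $n(x_2)a(\q)K_p$ respectively, where
$$
x_1=\frac1{s+u},\qquad x_2=\frac v{1+sv},\qquad x_1-x_2=\frac{1-uv}{(s+u)(1+sv)}\in\Z_p^\times .
$$
Since $\chi$ is primitive, only $|y|=\q$ contributes to the integral defining $\cZ_p$. There both $W_{\nu,p}(a(y\q))$ equal $1$, and we obtain a Gauss sum times $\chi(x_1-x_2)$. Replacing $(u,v)$ by $(su,v/s)$, we find that $|\cZ_p(\gamma_s)|\asymp(\q R)^{-1}|\mathfrak C(s)|$, where
$$
\mathfrak C(s)=\sum_{u,v\in P\Z/\q\Z}e\Big(\frac{\alpha su-\beta v/s}\q\Big)\chi(1-uv)\,\overline\chi(1+u)\,\overline\chi(1+v).
$$
Here $p$-adic integers in the numerator are read modulo $\q$. If $R=1$, then $\mathfrak C(s)=1$ and \eqref{goal} follows.

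Let $R>1$. Admissibility gives $P^3\in12\q\Z_p$, and $4\mid P$ if $p=2$. By the $p$-adic logarithm, there is a unit $\eta$ with
$$
\chi(1+x)=e\big(\eta(x-x^2/2)/\q\big)\qquad(x\in P\Z_p).
$$
Choose $\alpha=\eta$ and $\beta=-\eta$, and write $s=1+c$, $u=v+x$. The phase in $\mathfrak C(s)$ becomes $\eta(c^2v/s+cx+x^2/2)/\q$. Summing over $v$ gives
$$
\mathfrak C(1+c)=R\cdot\mathbf 1_{R\mid c^2}\cdot\mathfrak g(c),\qquad\mathfrak g(c)=\sum_{x\in P\Z/\q\Z}e\Big(\frac{\eta(cx+x^2/2)}\q\Big).
$$

Shifting $x$ by $2\max(R,P)$ does not change $x^2/2$ modulo $\q$. So for $c\in\Z_p$ we have $\mathfrak g(c)=0$ unless $\min(R,P)\mid2c$. For admissible $R$, this condition implies $p\mid c$ and $R\mid c^2$. By Parseval's identity,
$$
\int_{\Z_p^\times}|\mathfrak C(s)|^2ds=R^2\int_{\Z_p}|\mathfrak g(c)|^2dc=R^3 .
$$
This gives \eqref{goal}, and completes the proof of Lemma \ref{padic} and of Theorem \ref{main}.

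\end{document}
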